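\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\cost}{\mathsf{cost}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\rob}{\mathsf{rob}}
\newcommand{\tg}{\mathsf{tag}}
\newcommand{\Sb}{\overline{S}}

\title{Tight Bounds for Uniform Buy-at-Bulk Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the uniform buy-at-bulk problem, each of $k$ terminal pairs $\{s_i,t_i\}$ sends its demand along a path in an $n$-vertex graph. An edge of length $c_e$ and load $x$ costs $c_e\,g(x)$, where $g$ is concave. Steiner forest and rent-or-buy are special cases, and both have constant-factor approximations. For general $g$, the best known bounds have been an $O(\log n)$-approximation from tree embeddings and a hardness of $\Omega(\log^{1/4-\varepsilon}n)$.

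\medskip\noindent
We study the following algorithm:
\begin{quote}
\emph{Solve rent-or-buy at geometrically spaced prices. Modify each solution so that every pair uses a single bought tree, which it enters and leaves at two hubs. Route each pair through its hubs at successive prices, using light spanners to move from hub to hub.}
\end{quote}
Our main result is that this algorithm is an $O(\log k/\log\log k)$-approximation, and that this ratio is optimal up to a constant factor unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The same holds with $n$ in place of $k$.

\medskip\noindent
The algorithm outputs one routing that is good for all concave $g$ at once, whereas the hardness holds even for a single cable type. In planar graphs and doubling metrics, the algorithm is a constant-factor approximation.
\end{abstract}

\section{Introduction}

An instance of \emph{uniform buy-at-bulk} consists of an undirected graph with $n$ vertices and edge lengths $c_e$, terminal pairs $\{s_i,t_i\}_{i=1}^k$ with demands $w_i$, and a nondecreasing concave function $g$ with $g(0)=0$. A solution chooses a path for each pair. If $x_e$ is the total demand routed over edge $e$, the solution costs $\sum_e c_e\,g(x_e)$. When $g$ is constant on positive loads, this is the Steiner forest problem, which has constant-factor approximations by primal-dual methods~\cite{AKR95,GW95} and, as Gupta and Kumar~\cite{GK15} showed, by a greedy algorithm. When $g(x)=\min(x,M)$, it is the \emph{rent-or-buy} problem. The strict cost shares for Steiner forest studied in~\cite{GKPR07,FKLS10,GK15} were introduced to solve this case, and they again give constant factors.

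How much of this survives for general economies of scale has been open for a long time. Awerbuch and Azar~\cite{AA97} reduced the problem to tree embeddings, which gives an $O(\log n)$-approximation~\cite{FRT04}. Andrews~\cite{And04} showed hardness of $\Omega(\log^{1/4-\varepsilon}n)$ unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(n^{\mathrm{polylog}\,n})$. To our knowledge, neither bound has been improved since 2004. We improve both, and the new bounds match.

\begin{theorem}\label{thm:main}
There is a randomized polynomial-time algorithm that is not told $g$ and outputs a single routing with the following property. With high probability, for every nondecreasing concave $g$ with $g(0)=0$, the routing costs $O(\log\kappa/\log\log\kappa)$ times the optimum for $g$, where $\kappa=\max\{16,\min(n,k)\}$.
\end{theorem}

\begin{theorem}\label{thm:hard}
There is a constant $\varepsilon>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, no polynomial-time algorithm approximates uniform buy-at-bulk within $\varepsilon\log n/\log\log n$, or within $\varepsilon\log k/\log\log k$. This holds even if all lengths and demands are $1$ and $g(x)=1+x/D$ for $x>0$, where $D$ is part of the input.
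\end{theorem}

Since $\lceil x/D\rceil\le 1+x/D\le 2\lceil x/D\rceil$ for $x>0$, Theorem~\ref{thm:hard} also applies to installing copies of a single cable of capacity $D$. Our algorithm depends on the graph only through the quality of its light spanners, so it does better when these are good.

\begin{theorem}\label{thm:planar}
In planar graphs, and in graphs whose shortest-path metric has bounded doubling dimension, Theorem~\ref{thm:main} holds with ratio $O(1)$.
\end{theorem}

\subsection{Ideas and Techniques}

We first describe the algorithm. Every concave $g$ is a nonnegative combination of rent-or-buy functions. So the task is to combine the rent-or-buy solutions for the different prices $M$ into one routing. A path in such a solution may alternate many times between bought trees and rented edges. If we reroute each of its pieces using the solution for the next price, the stretch is multiplied at every price.

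Our first step removes this difficulty. At a constant loss, \emph{any} set of bought edges can be extended so that \emph{every} pair needs only one bought tree. To show this, we give each bought tree a budget equal to its length and let it spend the budget on growing a moat. On any path, consider the tree whose budget lasts longest. Each other tree on the path either gets connected to it, or has spent its whole budget on moats that the path crosses. In the second case, the rent already paid by the path is enough to cross that tree too.

After this step, a pair is described at each price by two points, its \emph{hubs}. Its route only has to visit these points in order. We show that the links between hubs of consecutive prices have a cheap Steiner forest, and we route them on light spanners. The stretch is now paid only once.

For the lower bound, we start as Andrews~\cite{And04} does. We turn a constraint system into a random graph with few short cycles, in which each pair has one short path for every satisfying tuple of a constraint. This graph has \emph{toll} edges, which encode an assignment, and many \emph{free} edges, which should have length but no fixed cost. The uniform problem has no such edges, so their fixed cost has to be absorbed. We take many copies of the graph and glue them along the free edges, so that each free edge is shared by polylogarithmically many copies. Gluing can create shortcuts. To control them, we give every connected piece of free edges a random \emph{tag}, and glue according to an independent hash function for each tag. A short walk that leaves its own copy must then return to it at the tag where it left, and we show that this gains nothing. All degrees stay polylogarithmic, so ``short'' can mean $\Omega(\log n/\log\log n)$, while the intended paths have constant length.

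\subsubsection{Outline of Paper}

Related work and definitions are in Sections~\ref{sec:related} and~\ref{sec:prelim}. We state the algorithm in Section~\ref{sec:algo} and analyze it in Section~\ref{sec:analysis}, which proves Theorems~\ref{thm:main} and~\ref{thm:planar}. Section~\ref{sec:lower} proves Theorem~\ref{thm:hard}, and can be read on its own.

\subsection{Related Work}\label{sec:related}

The factor of $2$ for Steiner forest~\cite{AKR95,GW95} was recently beaten by Ahmadi et al.~\cite{AGH25} and by Gupta and Traub~\cite{GT25}. The first constant factor for multicommodity rent-or-buy is due to Kumar, Gupta, and Roughgarden~\cite{KGR02}. Simpler algorithms based on sampling and strict cost shares followed~\cite{GKPR07,FKLS10}, and the cost shares of~\cite{GK15} can be used in the same way. Our first step uses moat growing with budgets and activity times, as in~\cite{GW95,GKPR07,KLS05}. In Lemma~\ref{lem:links} we pay for joining two trees by charging one of them, which adapts the width argument of Gupta and Kumar~\cite{GK15}.

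Buy-at-bulk design was introduced by Salman et al.~\cite{SCRS01}. Mansour and Peleg~\cite{MP94} used light spanners for a single cable type. With the spanners of~\cite{CW18}, their method already gives $O(\log n/\log\log n)$ for that case, and Theorem~\ref{thm:hard} shows that this is optimal. For a single sink, Guha, Meyerson, and Munagala~\cite{GMM09} gave a constant factor. Goel and Estrin~\cite{GE05} asked for one solution that is good for all concave functions, and Goel and Post~\cite{GP12} achieved a constant factor in this sense for a single sink. We take from the latter the idea of layering geometrically separated rent-or-buy solutions.

In the \emph{nonuniform} problem every edge has its own cost function; see~\cite{And04,CHKS10}, and Gholami and Hajiaghayi~\cite{GH26} for recent bounds. Lower bounds for that problem do not carry over to the uniform one. The coloring in Claim~\ref{cl:color} is analogous to the walls used in small-cancellation theory~\cite{Wis04}, but we need nothing from that theory.

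\subsection{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ have positive lengths $c_e$ and shortest-path distance $d$. For $F\subseteq E$, let $c(F)$ be its total length, and let $d_F$ be the distance after the edges of $F$ are given length zero. The \emph{components} of $F$ are those of $(V,F)$, including isolated vertices. We assume $0<d(s_i,t_i)<\infty$ and $w_i>0$ for all $i$. Let $w_{\min}=\min_i w_i$ and $W=\sum_i w_i$.

For a routing with loads $x_e$, let $\cost_M=\sum_e c_e\min(x_e,M)$. The rent-or-buy optimum is
\[
\rob(M)=\min_{F\subseteq E}\Big\{M\,c(F)+\sum_i w_i\,d_F(s_i,t_i)\Big\}.
\]
Every routing has $\cost_M\ge\rob(M)$, as we see by taking $F=\{e:x_e\ge M\}$.

\begin{fact}\label{fct:concave}
If a routing has $\cost_M\le\gamma\cdot\rob(M)$ for all $M\in[w_{\min},W]$, then it is a $\gamma$-approximation for every nondecreasing concave $g$ with $g(0)=0$.
\end{fact}
\begin{proof}
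Let $M_1<\dots<M_p$ be the positive loads that occur in this routing or in an optimal routing for $g$. They lie in $[w_{\min},W]$. Put $M_0=0$, and let $\mu_h$ be the slope of the chord of $g$ between $M_{h-1}$ and $M_h$. Then $\mu_1\ge\dots\ge\mu_p\ge\mu_{p+1}:=0$, and $g(x)=\sum_h(\mu_h-\mu_{h+1})\min(x,M_h)$ at all these loads. Now compare the two routings term by term.
\end{proof}

A nondecreasing subadditive $g$, such as the cost of the cheapest combination of several cable types, is within a factor $2$ of the concave function $\inf_{y>0}g(y)(1+x/y)$ on $x>0$. So our upper bounds cover these functions as well.

The algorithm uses two known results.

\begin{theorem}[\cite{GKPR07,FKLS10}]\label{thm:rob}
There is a constant $\beta$ and a randomized polynomial-time algorithm that, given $M$, finds with high probability a set $F$ with $M\,c(F)+\sum_i w_i\,d_F(s_i,t_i)\le\beta\cdot\rob(M)$.
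\end{theorem}

An \emph{$\alpha$-spanner} for $U\subseteq V$ is an edge set whose length is at most $\alpha$ times that of a minimum Steiner tree on $U$, and which contains a $u$-$v$ path of length at most $\alpha\,d(u,v)$ for all $u,v\in U$.

\begin{theorem}[Chechik and Wulff-Nilsen~\cite{CW18}]\label{thm:spanner}
For every integer $t\ge1$ and every metric on $p$ points, one can find in polynomial time a graph on these points with stretch $O(t)$ and length $O(p^{1/t})$ times that of a minimum spanning tree.
\end{theorem}

Apply this to the metric $(U,d)$ with $t=\lceil2\log\kappa/\log\log\kappa\rceil$, and replace each edge by a shortest path. This gives $\alpha$-spanners with $\alpha=O(\log\kappa/\log\log\kappa)$ for all sets $U$ of at most $4k$ vertices in one component of $G$.

\section{The Hub Algorithm}\label{sec:algo}

\begin{definition}[Hub solution]
A \emph{hub solution} consists of an edge set $F$ and, for each pair $i$, two \emph{hubs} $s_i',t_i'$ in the same component of $F$. Its \emph{length} is $c(F)$. The \emph{detour} of pair $i$ is $\rho_i=d(s_i,s_i')+d(t_i,t_i')$, and the \emph{rent} of the solution is $\sum_i w_i\rho_i$.
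\end{definition}

The two hubs may coincide. The following theorem, proved in Section~\ref{sec:onetree}, turns any edge set into a hub solution.

\begin{theorem}[One tree per pair]\label{thm:onetree}
Given $F\subseteq E$, one can find in polynomial time a hub solution of length at most $3c(F)$ in which $\rho_i\le2d_F(s_i,t_i)$ for every pair $i$.
\end{theorem}

The algorithm is as follows.
\begin{quote}
\begin{enumerate}
\item[(i)] \emph{Candidates.} Apply Theorem~\ref{thm:rob} to each price $M=2^p w_{\min}<2W$, for $p=0,1,\dots$. To the resulting edge sets add two more: the empty set, and a union of shortest $s_i$-$t_i$ paths. Convert each set to a hub solution by Theorem~\ref{thm:onetree}.

\item[(ii)] \emph{Levels.} Round the length and the rent of each candidate up to powers of two, leaving zeros unchanged. Keep one candidate for each rounded pair that is minimal in the coordinatewise order. Number these \emph{levels} $0,1,\dots,J$ by decreasing length. Level $j$ has edge set $F_j$, hubs $s_i^j,t_i^j$, detours $\rho_i^j$, rounded length $B_j$, and rounded rent $R_j$.

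\item[(iii)] \emph{Links.} Let $j(i)$ be the first level with $\rho_i^{j}\ge d(s_i,t_i)/2$. For $1\le j<j(i)$, give pair $i$ the two \emph{side links} $(s_i^{j-1},s_i^j)$ and $(t_i^{j-1},t_i^j)$ at level $j$. For $j=j(i)$, give it the \emph{top link} $(s_i^{j-1},t_i^{j-1})$ at level $j$.

\item[(iv)] \emph{Networks.} For each $j\ge1$, start with $E_j=F_{j-1}\cup F_j$. Scan the links of level $j$, and whenever the ends of a link are not yet connected in $E_j$, add a shortest path between them. For each component of $E_j$, build an $\alpha$-spanner for the ends of the level-$j$ links in it. Let $N_j$ be the union of these spanners.
\end{enumerate}
Finally, route each level-$j$ link on a shortest path in $N_j$. For each pair, concatenate the paths of its links and remove cycles.
\end{quote}
The number of prices is polynomial in the size of the input, and so is the running time. The function $g$ is never used.

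\section{The Analysis for the Hub Algorithm}\label{sec:analysis}

We first show that the levels are geometrically separated and cover all prices. We then prove Theorem~\ref{thm:onetree}, and finally charge the networks $N_j$ to the levels. Throughout, we assume that all calls to Theorem~\ref{thm:rob} succeed.

\subsection{Properties of the Levels}

\begin{claim}\label{cl:levels}
We have $R_0=0$ and $B_J=0$. For $j\ge1$ we have $B_j\le B_{j-1}/2$ and $R_{j-1}\le R_j/2$. For each $M\in[w_{\min},W]$, some level $j$ has $MB_j+R_j\le12\beta\cdot\rob(M)$.
\end{claim}
\begin{proof}
The rounded pair of every candidate is coordinatewise at least that of some level. The two extra candidates have length zero and rent zero respectively, so $B_J=R_0=0$. Along the levels, the $B_j$ strictly decrease and the $R_j$ strictly increase. They are powers of two or zero, which gives the second statement.

For the third, step (i) considers a price $M'\in[M,2M)$, and $\rob(M')\le2\,\rob(M)$. The hub solution for $M'$ therefore has $M\cdot\text{length}+\text{rent}\le3\beta\cdot\rob(M')\le6\beta\cdot\rob(M)$. Rounding loses another factor of two.
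\end{proof}

At level $0$ all detours are zero, so $s_i^0=s_i$ and $t_i^0=t_i$. At level $J$ the edge set is empty, so $s_i^J=t_i^J$ and $\rho_i^J\ge d(s_i,t_i)$. Hence $j(i)$ exists and $1\le j(i)\le J$. The links of pair $i$ form the sequence
\[
s_i=s_i^0,\ s_i^1,\ \dots,\ s_i^{j(i)-1},\ t_i^{j(i)-1},\ \dots,\ t_i^1,\ t_i^0=t_i,
\]
so the output is a feasible routing.

\subsection{A Solution with One Tree per Pair}\label{sec:onetree}

\begin{proof}[Proof of Theorem~\ref{thm:onetree}]
Contract each component of $F$ to a \emph{supernode}, obtaining the graph $G/F$. Give each supernode $z$ a budget $b_z$ equal to the length of the edges of $F$ inside it. A supernode is \emph{alive} while its remaining budget is positive.

We grow moats in $G/F$. The moats partition the supernodes, and are initially singletons. A moat is \emph{active} if it contains an alive supernode. Each active moat $S$ raises a variable $y_S$ at unit rate, and takes the increase from the budget of its first alive supernode in some fixed order. When an edge $e$ between two moats becomes tight, meaning $\sum_{S:e\in\delta(S)}y_S=c_e$, we add it to a forest $T$ and merge the two moats. The process ends when no supernode is alive, after at most $2n$ mergers and deaths. At that point $\sum_S y_S=c(F)$, and $\sum_{S:e\in\delta(S)}y_S\le c_e$ for all $e$.

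Call two supernodes \emph{tied} if at some moment they are both alive and in the same moat. Let $F^+$ be the union of the paths in $T$ between tied supernodes, and let $F'=F\cup F^+$.

\medskip\noindent\textbf{Bounding the length.}
Fix a moment and contract the current moats. The edges of $F^+$ between moats form a forest, because each moat is spanned by a subtree of $T$. We claim that no inactive moat $S$ has degree one in this forest. Otherwise, the single edge leaving $S$ lies on the path between two tied supernodes, and exactly one of them is in $S$. They have not shared a moat so far, and the one in $S$ is already dead, so they cannot be tied. Hence the active moats have average degree at most two. All edges of $F^+$ are tight, so
\[
c(F^+)=\sum_S y_S\,|F^+\cap\delta(S)|\le2\sum_S y_S=2c(F).
\]

\noindent\textbf{Bounding the detours.}
Let $P$ be a shortest $s_i$-$t_i$ path in $G/F$, so that $c(P)=d_F(s_i,t_i)$. Let $z^\star$ be a supernode of $P$ that stays alive longest, and let $C$ be the component of $F'$ containing it. Consider a supernode $z$ of $P$ outside $C$. It is not tied to $z^\star$, and $z^\star$ is alive whenever $z$ is. So every moat for which $z$ pays contains $z$ but not $z^\star$, and is crossed by $P$. Each budget is spent completely, and each increase of a variable is paid by only one supernode. Therefore
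\[
\sum_{z\in P,\ z\not\subseteq C}b_z\ \le\sum_{S:\ \delta(S)\cap P\ne\emptyset}y_S\ \le\ c(P).
\]
Follow $P$ from $s_i$ in the graph $G$, crossing each supernode on its edges of $F$, and let $s_i'$ be the first vertex of $C$ that is reached. Define $t_i'$ in the same way from $t_i$. The two walks use disjoint parts of $P$, and crossing a supernode $z$ takes length at most $b_z$. Hence $\rho_i\le2c(P)$.
\end{proof}

\subsection{Charging the Links to the Levels}

The \emph{length} of a link is the distance between its ends, and its \emph{weight} is the demand of its pair.

\begin{lemma}\label{lem:links}
For each $j\ge1$:
\begin{enumerate}
\item[(a)] the sum of weight times length over the links of level $j$ is at most $3R_j$;
\item[(b)] $c(E_j)\le5B_{j-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda_i=d(s_i,t_i)$. The two side links of pair $i$ at level $j$ have total length at most $\rho_i^{j-1}+\rho_i^j$. A top link at level $j$ has length at most $\lambda_i+\rho_i^{j-1}\le2\rho_i^j+\rho_i^{j-1}$. So the sum in (a) is at most $R_{j-1}+2R_j\le3R_j$.

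For (b), the ends of a top link are already connected in $F_{j-1}$, so paths are added only for side links. If pair $i$ has side links at level $j$, then $\rho_i^{j-1}$ and $\rho_i^j$ are both less than $\lambda_i/2$. So each of these links has length less than $\lambda_i$. Moreover, $d(s_i^j,t_i^j)\ge\lambda_i-\rho_i^j>\lambda_i/2$, so the component of $F_j$ containing these two hubs has length more than $\lambda_i/2$. The same holds at level $j-1$. Thus each end of a side link lies in a component of $F_{j-1}\cup F_j$ whose length is at least half that of the link.

The links for which step (iv) adds a path form a forest on the components of $F_{j-1}\cup F_j$. Root this forest, and charge each link to its child component. Every component is charged at most once, by at most twice its length. Hence $c(E_j)\le3(B_{j-1}+B_j)\le5B_{j-1}$.
\end{proof}

\begin{theorem}\label{thm:alpha}
The output satisfies $\cost_M\le120\,\alpha\beta\cdot\rob(M)$ for all $M\in[w_{\min},W]$.
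\end{theorem}
\begin{proof}
Each component of $E_j$ connects the link ends that lie in it, so $c(N_j)\le\alpha\,c(E_j)\le5\alpha B_{j-1}$. Let $x_e^j$ be the load that the links of level $j$ place on $e$. The two ends of each link belong to the same spanner, so $\sum_e c_e\,x_e^j\le3\alpha R_j$.

Fix $M$, and let $h$ be the level given by Claim~\ref{cl:levels}. We rent for the links of levels up to $h$, and buy the networks of the higher levels. That is, for every edge $e$,
\[
\min(x_e,M)\le\sum_{j=1}^{h}x_e^j+M\sum_{j=h+1}^{J}\mathbf 1[e\in N_j].
\]
By Claim~\ref{cl:levels}, both resulting sums are geometric:
\[
\cost_M\le3\alpha\sum_{j=1}^{h}R_j+5\alpha M\sum_{j=h+1}^{J}B_{j-1}\le6\alpha R_h+10\alpha MB_h\le120\,\alpha\beta\cdot\rob(M).\qedhere
\]
\end{proof}

The links of one level have at most $4k$ ends, so we may take $\alpha=O(\log\kappa/\log\log\kappa)$. With Fact~\ref{fct:concave}, this proves Theorem~\ref{thm:main}.

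\subsection{An Extension to Planar Graphs and Doubling Metrics}

Theorem~\ref{thm:alpha} holds for any $\alpha$ for which step (iv) can be carried out. Klein~\cite{Kle06} constructs an $O(1)$-spanner, in our sense, for every vertex subset of a planar graph. Gottlieb~\cite{Got15} constructs graphs of constant stretch and length $O(1)$ times the minimum spanning tree for every metric of bounded doubling dimension; see also~\cite{BLW19}. Subsets of such a metric again have bounded doubling dimension. Both constructions run in polynomial time, and Theorem~\ref{thm:planar} follows.

\section{A Matching Lower Bound}\label{sec:lower}

A \emph{constraint system} of arity $\ell$ over an alphabet $\Sigma$ has $m$ constraints. Each is on $\ell$ distinct variables and has a nonempty set of satisfying tuples. The \emph{value} of the system is the largest fraction of constraints satisfied by one assignment. We use the following form of the PCP theorem, which builds on~\cite{RS97,AS03}.

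\begin{theorem}[Dinur, Fischer, Kindler, Raz, and Safra~\cite{DFKRS11}]\label{thm:pcp}
There is an absolute constant $\ell\ge2$ such that, for every constant $b\ge 1$, there is a polynomial-time reduction from SAT formulas of size $n_0$ to constraint systems of arity $\ell$ with $|\Sigma|\le(\log n_0)^{O(b)}$. Satisfiable formulas give value $1$, and unsatisfiable formulas give value at most $(\log n_0)^{-b}$.
\end{theorem}

Their result gives quadratic equations with $O(1)$ variables each and soundness $2/|\mathbb F|$, for fields of size up to $2^{\sqrt{\log n_0}}$. We take a field of polylogarithmic size, and pad short constraints with new variables. Our reduction is the following.

\begin{theorem}\label{thm:reduction}
Fix integers $\ell\ge2$ and $a\ge1$. Suppose we are given a sufficiently large integer $r$ and a constraint system of arity $\ell$ with $|\Sigma|\le r^a$ and $m\le2^{r^2}$. In randomized time $\mathrm{poly}(m)\cdot r^{O(r)}$ we can construct a number $\Pi$ and a buy-at-bulk instance with unit lengths, unit demands, and $g(x)=1+x/r^2$ for $x>0$, such that:
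\begin{enumerate}
\item[(a)] if the system has value $1$, then $\opt\le O(\Pi)$;
\item[(b)] if it has value at most $r^{-(3\ell+1)}$, then $\opt>r\Pi/4$ with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Here and below, hidden constants depend only on $\ell$ and $a$, and $o(1)$ refers to $r\to\infty$. Before proving this theorem, we derive the hardness result from it.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply Theorem~\ref{thm:pcp} with $b=3\ell+1$, and let $r=\lceil\log n_0/\log\log n_0\rceil$. For large $n_0$ we have $r\le\log n_0\le r^2$, so Theorem~\ref{thm:reduction} applies with a constant $a$. Since $r^{O(r)}=\mathrm{poly}(n_0)$, the reduction takes polynomial time, and $n,k\le\mathrm{poly}(n_0)$. The gap $\Omega(r)$ is therefore both $\Omega(\log n/\log\log n)$ and $\Omega(\log k/\log\log k)$. An algorithm with a ratio below this gap would put SAT in BPP.
\end{proof}

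One can also use Raz's parallel repetition theorem~\cite{Raz98} in place of Theorem~\ref{thm:pcp}, with $\ell=2$ and $r=\lceil\log n_0\rceil$. This gives the same bound unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{O(\log\log n)})$.

\subsection{Defining the Instance}

Let $\deg(v)\ge1$ be the number of constraints that contain variable $v$. We use the parameters
\[
B=r^{a\ell},\qquad D=r^2,\qquad\tau=a\ell+12,\qquad L=\ell\tau,\qquad q=2LBD,\qquad Q=m\,r^{Cr}.
\]
Each constraint has at most $B$ satisfying tuples, and $\tau$ and $L$ are constants. The constant $C$ is fixed in Section~\ref{sec:goodproof}. Elements of $[Q]$ are called \emph{tags}.

\paragraph{The template graph $K$.}
A \emph{literal} is a pair $(v,\sigma)$ of a variable and a value. It owns $N_v=\deg(v)\,Q^2$ \emph{toll edges}, one for each triple $(o,u,u')\in[\deg(v)]\times[Q]\times[Q]$. Each toll edge $f$ has two endpoints $f^-,f^+$ of its own, with tags $u$ and $u'$ respectively.

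For each constraint, on variables $v_1,\dots,v_\ell$ say, we create $DQ^2$ independent \emph{gadgets}. A gadget $\gamma$ has two vertices $s_\gamma,t_\gamma$ and one \emph{branch} for each satisfying tuple $(\sigma_1,\dots,\sigma_\ell)$. A branch is a sequence $s_\gamma=z_0,z_1,\dots,z_L=t_\gamma$, where $z_1,\dots,z_{L-1}$ are new vertices. All these vertices are called \emph{junctions}, and they receive independent uniformly random tags.

A branch has \emph{positions} $j=1,\dots,L$, and position $j$ lies between $z_{j-1}$ and $z_j$. Let $i\in[\ell]$ satisfy $i\equiv j\pmod\ell$. Position $j$ picks $o\in[\deg(v_i)]$ uniformly and independently, and \emph{uses} the toll edge $f$ of the literal $(v_i,\sigma_i)$ with triple $(o,\tg(z_{j-1}),\tg(z_j))$. We add the two \emph{free edges} $z_{j-1}f^-$ and $f^+z_j$. So each branch gives an $s_\gamma$-$t_\gamma$ walk with $3L$ edges, and every free edge joins two vertices with the same tag.

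The $\tau$ positions of a branch that belong to one literal form a \emph{strand}. There are $mDQ^2$ gadgets and at most $2LB\cdot mDQ^2=qmQ^2$ free edges. For a fixed toll edge of variable $v$, at most $\deg(v)DQ^2\cdot B\tau$ positions can use it, each with probability $1/N_v$. So the expected number of positions that use it is at most
\begin{equation}\label{eq:delta}
\Delta:=\tau BD=r^{O(1)}.
\end{equation}

\paragraph{The graph $G$.}
Let $X$ and $Y$ be sets with $|X|=qQ$ and $|Y|=Q$. Elements of $X$ are called \emph{copies}. For each tag $u$, choose an independent uniformly random function $h_u:X\to Y$. The vertex set of $G$ is $V(K)\times Y$. For a vertex $w$ of $K$ and a copy $x$, write
\[
w[x]=\big(w,\ h_{\tg(w)}(x)\big).
\]
The graph $G$ has two kinds of edges, all of length one:
\begin{itemize}
\item for each free edge $ww'$ of $K$ and each $y\in Y$, a free edge joining $(w,y)$ and $(w',y)$;
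\item for each toll edge $f$ of $K$ and each $x\in X$, a toll edge $(f,x)$ joining $f^-[x]$ and $f^+[x]$.
\end{itemize}
Free edges of $K$ preserve tags, so for each $x$ the map $w\mapsto w[x]$ embeds $K$ in $G$. For each gadget $\gamma$ and copy $x$ there is a unit demand $(\gamma,x)$ between $s_\gamma[x]$ and $t_\gamma[x]$. Parallel edges can be avoided by subdividing every edge, which doubles all costs.

Let $\Pi=mQ^2|X|$. There are $k=D\Pi$ demands and at most $qmQ^2|Y|=\Pi$ free edges. A routing that uses the edge set $H$ costs
\begin{equation}\label{eq:cost}
|H|+\frac1D\cdot(\text{total length of its paths}).
\end{equation}

\subsection{Analysis}

We need two definitions. The first concerns the toll edges bought in one copy.

\begin{definition}[Closed]
Let $S$ be a set of toll edges of $K$. A position is \emph{missing} from $S$ if its toll edge is not in $S$. The set $S$ is \emph{closed} if no branch has exactly one missing position. It \emph{serves} a gadget if some branch of the gadget has no missing position.
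\end{definition}

The second says that the neighborhood of a demand has no accidental coincidences. A \emph{chain} from $\gamma$ is a sequence of distinct gadgets $\gamma=\gamma_1,\dots,\gamma_p$, where each $\gamma_i$ with $i\ge2$ has a specified \emph{entry position} whose toll edge is also used by an earlier gadget of the sequence. All junctions of a chain are called \emph{fresh}, except the two at each entry position. For a set $U$ of tags, the \emph{hash graph} $\mathcal B_U$ is the bipartite graph on $X$ and $U\times Y$ that joins $x$ to $(u,h_u(x))$ for every $u\in U$.

\begin{definition}[Good]\label{def:good}
A demand $(\gamma,x)$ is \emph{good} if both of the following hold.
\begin{enumerate}
\item[(G1)] In every chain from $\gamma$ with at most $2r+1$ gadgets, the fresh junctions have distinct tags.
\item[(G2)] If $U$ is the set of tags on a walk in $K$ that starts at $s_\gamma$ and has at most $r$ edges, then $\mathcal B_U$ has no cycle through $x$ of length at most $2(r+1)$.
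\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:closed}
Suppose the constraint system has value at most $r^{-(3\ell+1)}$. With probability $1-o(1)$, every set of at most $rmQ^2$ toll edges of $K$ is contained in a closed set that serves at most a $4/r$ fraction of the gadgets.
\end{lemma}

\begin{lemma}\label{lem:good}
With probability $1-o(1)$, at most a $2/r$ fraction of the demands are not good.
\end{lemma}

\begin{lemma}\label{lem:long}
Let $(\gamma,x)$ be good, and let $\Sb$ be a closed set that does not serve $\gamma$. Then every path in $G$ from $s_\gamma[x]$ to $t_\gamma[x]$ with at most $r$ edges contains an edge $(f,x)$ with $f\notin\Sb$.
\end{lemma}

We postpone the proofs of these lemmas, and first show that they give the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
For (a), fix a satisfying assignment. Route each demand $(\gamma,x)$ in copy $x$, along the branch of $\gamma$ that agrees with the assignment. These routes use at most $\Pi$ free edges and at most $\sum_v N_v|X|=\ell\Pi$ toll edges, and each has length at most $3L$. By~\eqref{eq:cost}, $\opt\le(1+\ell+3L)\Pi$.

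For (b), assume the events of Lemmas~\ref{lem:closed} and~\ref{lem:good} occur, and suppose some routing costs at most $r\Pi/4$. Let $H$ be its edge set, and let $S_x=\{f:(f,x)\in H\}$. Then $\sum_x|S_x|\le r\Pi/4$, so at least three quarters of the copies have $|S_x|\le rmQ^2$. For each such copy, let $\Sb_x\supseteq S_x$ be the closed set from Lemma~\ref{lem:closed}. At least a $3/4-6/r\ge1/2$ fraction of all demands $(\gamma,x)$ are good, belong to such a copy, and have $\gamma$ not served by $\Sb_x$. By Lemma~\ref{lem:long}, their paths have more than $r$ edges. So the routing costs more than $(k/2)\,r/D=r\Pi/2$, a contradiction.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:closed}}

Let $Z$ be a set of toll edges of one literal. We say that $Z$ \emph{hits} a strand of this literal if at most one position of the strand is missing from $Z$.

\begin{claim}\label{cl:sparse}
With probability $1-o(1)$, for every literal $(v,\sigma)$, every nonempty set $Z$ of at most $N_v/r$ of its toll edges hits fewer than $|Z|/2$ strands.
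\end{claim}
\begin{proof}
Fix a literal and write $N=N_v$. The literal has at most $DBN$ strands, and they lie on distinct branches. Since $\ell\ge2$, a strand contains no two consecutive positions, and it contains at most one of the positions $1$ and $L$. From each strand choose $\tau-1$ positions other than $1$ and $L$. No two chosen positions share a junction, even if they are in different strands. So their toll edges are independent and uniform among the $N$ edges of the literal.

Fix $Z$ with $|Z|=z$, and let $p=z/N\le1/r$. If $Z$ hits a strand, then at least $\tau-2$ of the chosen positions of that strand use edges of $Z$. These events are independent over the strands, and each has probability at most $\tau p^{\tau-2}$. With $y=\lceil z/2\rceil$, the probability that $Z$ hits at least $y$ strands is at most
\[
\binom{DBN}{y}\big(\tau p^{\tau-2}\big)^y\le\big(2e\,\tau DB\,p^{\tau-3}\big)^y\le\Big(\frac{2e\tau}{r}\,p^6\Big)^y\le\Big(\frac{p^3}{4e}\Big)^z.
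\]
The second step uses $DB=r^{a\ell+2}$ and $\tau-3=(a\ell+3)+6$, and the third holds for large $r$. There are at most $(e/p)^z$ sets of size $z$. So the claim fails for this literal with probability at most
\[
\sum_{1\le z\le N/r}\Big(\frac{z^2}{4N^2}\Big)^z\le\frac1{N^2}\sum_{z\ge1}\frac{z^2}{4^z}\le\frac1{Q^4}.
\]
A union bound over the at most $\ell m r^a$ literals completes the proof.
\end{proof}

Assume the event of Claim~\ref{cl:sparse}, and let $|S|\le rmQ^2$. Call a literal $(v,\sigma)$ \emph{heavy} if $S$ contains more than $N_v/(2r)$ of its toll edges, and \emph{light} otherwise. We build $\Sb\supseteq S$ one literal at a time. For a heavy literal, we include all its toll edges.

For a light literal, let $Z$ initially consist of its $z_0$ edges in $S$. While some strand of the literal has exactly one position missing from $Z$, add the toll edge of that position to $Z$. If $z_0=0$, nothing is added. Otherwise the process stops in fewer than $z_0$ steps. Indeed, each step completes a new strand, so after $z_0$ steps we would have a set of size $2z_0\le N_v/r$ that hits $z_0$ strands, contradicting Claim~\ref{cl:sparse}. By the same claim, the final set $Z$ hits at most $z_0$ strands. We include it in $\Sb$.

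No strand has exactly one position missing from $\Sb$. A branch is a disjoint union of strands, so $\Sb$ is closed. It remains to count the gadgets that $\Sb$ serves.

\begin{itemize}
\item \textbf{Case I:} the serving branch involves a light literal. Then it contains a strand hit by the final set $Z$ of that literal. There are at most $|S|\le rmQ^2$ such strands in total, which accounts for at most a $1/r$ fraction of the $mDQ^2$ gadgets.

\item \textbf{Case II:} all literals of the serving branch are heavy. Let $\Lambda_v$ be the set of values $\sigma$ for which $(v,\sigma)$ is heavy. The constraint of the gadget then has a satisfying tuple with entries from these lists. By the definition of heavy, $\sum_v\deg(v)|\Lambda_v|\le2r|S|/Q^2\le2r^2m$. So at most a $2/r$ fraction of the constraints contain a variable with $|\Lambda_v|>r^3$. Suppose a $\theta$ fraction of the constraints contain no such variable and have a satisfying tuple from the lists. Picking a random value from each nonempty list satisfies at least a $\theta r^{-3\ell}$ fraction in expectation, so $\theta\le1/r$. All constraints have equally many gadgets, so this case accounts for at most a $3/r$ fraction.
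\end{itemize}
This proves Lemma~\ref{lem:closed}.\qed

\subsubsection{Proof of Lemma~\ref{lem:good}}\label{sec:goodproof}

In this proof, the hidden constants in the bounds $r^{O(1)}$ and $r^{O(r)}$ do not depend on $C$.

We start with (G1). If it fails for $\gamma$, take a shortest violating chain $\gamma_1,\dots,\gamma_p$. Some fresh junction of $\gamma_p$ has the same tag as another junction of the chain. We bound the expected number of such chains. The gadgets $\gamma_1,\dots,\gamma_{i-1}$ use at most $pBL$ toll edges, and all other gadgets are independent of them. So by~\eqref{eq:delta}, conditioned on their random choices, the expected number of choices for $\gamma_i$ and its entry position is at most $pBL\Delta$. Conditioned on the toll edge at the entry position of $\gamma_p$, its fresh tags are still independent and uniform. The chain has at most $2pBL$ junctions, so a repetition has probability at most $(2pBL)^2/Q$. Hence (G1) fails with probability at most
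\[
\sum_{p=1}^{2r+1}(pBL\Delta)^{p-1}\,\frac{(2pBL)^2}{Q}=\frac{r^{O(r)}}{Q}.
\]

We turn to (G2). The number of gadgets that use a given toll edge is a sum of independent indicators with mean at most $\Delta$. By a Chernoff bound, it exceeds $6\Delta+r^3$ with probability at most $2^{-r^3}$. There are only $2^{O(r^2)}$ toll edges, so with probability $1-o(1)$ the graph $K$ has maximum degree $r^{O(1)}$. Fix such a $K$. Then (G2) involves $r^{O(r)}$ walks, and each has a tag set $U$ with $|U|\le r+1$.

A cycle of length $2p$ through $x$ in $\mathcal B_U$ is described by distinct copies $x=x_0,x_1,\dots,x_{p-1}$ and tags $u_1,\dots,u_p\in U$ such that $h_{u_i}(x_{i-1})=h_{u_i}(x_i)$ for all $i$, where $x_p=x$. A copy has only one neighbor for each tag, so cyclically consecutive tags differ. The $p$ equations therefore involve $2p$ distinct hash values, and hold with probability $|Y|^{-p}$. Hence (G2) fails with probability at most
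\[
r^{O(r)}\sum_{p=2}^{r+1}|X|^{p-1}(r+1)^p\,|Y|^{-p}=r^{O(r)}\sum_{p=2}^{r+1}\frac{q^{p-1}(r+1)^p}{Q}=\frac{r^{O(r)}}{Q}.
\]

Choose $C$ so that both failure probabilities are at most $r^{-2}$. By Markov's inequality, with probability $1-o(1)$, each of the two conditions fails for at most a $1/r$ fraction of the demands.\qed

\subsubsection{Proof of Lemma~\ref{lem:long}}

Call two gadgets \emph{adjacent} if they use a common toll edge, and let $\Gamma$ be the set of gadgets within $r$ adjacency steps of $\gamma$. A walk in $K$ can pass from one gadget to another only through a toll edge that both use, or through one of its endpoints. So on a walk from $s_\gamma$ with at most $r$ edges, every toll edge is used by some gadget of $\Gamma$.

\begin{claim}\label{cl:color}
The tags can be colored with two colors so that $s_\gamma$ and $t_\gamma$ get different colors, and every toll edge of $\Sb$ used by a gadget of $\Gamma$ has both endpoints of the same color.
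\end{claim}
\begin{proof}
List $\Gamma$ in breadth-first order from $\gamma$. For each gadget other than $\gamma$, choose an entry position whose toll edge is also used by its parent. Any two gadgets of $\Gamma$, together with their ancestors, form a chain with at most $2r+1$ gadgets. So by (G1), all fresh junctions in $\Gamma$ have distinct tags. The other junctions repeat tags of earlier gadgets. Thus, when we reach a gadget in this order, the two junctions at its entry position are already colored, and we may color its other junctions freely. We maintain the invariant that every position with differently colored ends is missing from $\Sb$.

We start with $\gamma$. It is not served, so we can pick a missing position on each of its branches. Color the junctions before these positions red, and those after them blue.

Now consider a later gadget, with entry position $\pi$. If the two junctions at $\pi$ have the same color, give that color to the whole gadget. Otherwise, the invariant applied to the parent shows that $\pi$ is missing from $\Sb$. Since $\Sb$ is closed, the same branch has a second missing position $\pi'$. The junctions of this branch between $\pi$ and $\pi'$ include exactly one of the two junctions at $\pi$. Give all of them the color of that junction, and give the rest of the gadget the opposite color. Only $\pi$ and $\pi'$ have differently colored ends, so the invariant holds. At the end, color any remaining tags arbitrarily.
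\end{proof}

Suppose the lemma fails for some path. The first coordinates of its vertices form a walk in $K$ from $s_\gamma$ with at most $r$ edges. Let $U$ be the set of tags on this walk, and let $(f_1,x_1),\dots,(f_p,x_p)$ be the toll edges of the path, in order. Free edges change neither the tag nor the second coordinate. So the path passes through tags $u_0,\dots,u_p$, where $u_0=\tg(s_\gamma)$, $u_p=\tg(t_\gamma)$, and $f_i$ is crossed from tag $u_{i-1}$ to tag $u_i$. Setting $x_0=x_{p+1}=x$, we also have
\[
h_{u_i}(x_i)=h_{u_i}(x_{i+1})=:y_i\qquad\text{for }0\le i\le p.
\]
Hence $x_0,(u_0,y_0),x_1,\dots,(u_p,y_p),x_{p+1}$ is a closed walk in $\mathcal B_U$ of length at most $2(r+1)$.

Let $i<i'$ be two consecutive indices at which this closed walk is at $x$. It leaves $x$ to the node $(u_i,y_i)$, avoids $x$ in between, and returns from the node $(u_{i'-1},y_{i'-1})$. If these two nodes were different, there would be a cycle through $x$ of length at most $2(r+1)$, contradicting (G2). So $u_i=u_{i'-1}$.

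On the other hand, if $1\le i\le p$ and $x_i=x$, then $f_i\in\Sb$ by our assumption on the path. By Claim~\ref{cl:color}, the tags $u_{i-1}$ and $u_i$ then have the same color. Alternating these two observations along the walk shows that $u_0$ and $u_p$ have the same color. This contradicts Claim~\ref{cl:color}, and completes the proofs of Lemma~\ref{lem:long} and Theorem~\ref{thm:hard}.\qed

\end{document}
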